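# TQFTs do not distinguish 3-manifolds: a congruence theorem for the cobordism category

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 3$ we give arbitrarily large finite sets of closed aspherical $n$-manifolds, with pairwise non-isomorphic fundamental groups, on which every $n$-dimensional TQFT over every field is constant. No semisimplicity, unitarity or extendability is assumed. In particular, a faithful $n$-dimensional TQFT exists only for $n\le2$. The main step is a congruence theorem: in any finite-dimensional representation of the category of connected 3-dimensional cobordisms, $\mathrm{SL}_2(\mathbb Z)$ acts on the space of the torus by the product of a congruence representation and a commuting algebraic representation. This also extends the Ng–Schauenburg congruence theorem to non-semisimple modular categories. The proof uses the action of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ on profinite braid groups.

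## 1. Introduction

Manifolds are smooth, compact and oriented. An $n$-dimensional *TQFT* is a symmetric monoidal functor from the $n$-dimensional cobordism category to vector spaces over a field $k$. Its state spaces are automatically finite-dimensional.

Gajović, Petrić and Telebaković Onić [GPT] constructed a faithful 2-dimensional TQFT. Faithful 1-dimensional TQFTs were already known, and they asked whether one exists in dimension $n\geq3$. Behind this is a more basic question, discussed for instance by Calegari, Freedman and Walker [CFW]: what can 3-dimensional TQFTs, taken all together, distinguish?

### Previous results

* Ng and Schauenburg [NS] proved that the projective $\mathrm{SL}_2(\mathbb Z)$-representation of a *semisimple* modular category has a congruence kernel. Linear lifts are treated in [DLN]. In the non-semisimple case the image can be infinite. It has been computed in examples such as [FGST].
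* Using [NS], Funar [Fun] found arbitrarily large sets of torus bundles that have the same Turaev–Viro invariant for every spherical fusion category. His argument needs the fusion category, and does not apply to a general TQFT.
* In dimensions $\ge4$, limitations of TQFTs satisfying semisimplicity hypotheses were found by Reutter [Re], Reutter and Schommer-Pries [RS], and Novey [No]. Novey shows that such theories fail to detect homotopy type in every dimension $\ge5$.
* Without such hypotheses, Gripaios and Randal-Williams [GR] showed that TQFTs do not detect homotopy spheres of dimension $4j-1\ge7$ that bound parallelizable manifolds.
* In dimension 3 the universal pairing is positive [CFW]. So the null vectors that limit unitary TQFTs in higher dimensions do not exist there.

To my knowledge, both questions above were open for general 3-dimensional TQFTs.

### New results

For $A\in\Gamma:=\mathrm{SL}_2(\mathbb Z)$, let $M_A$ be the torus bundle with monodromy $A$. For $r\ge1$ put
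$$A_j=\begin{pmatrix}2&25^{j}\\ 25^{2r-j}&(25^{2r}+1)/2\end{pmatrix},\qquad 0\le j\le r. \tag{1}$$

**Theorem A.** *Let $n\ge3$. The $r+1$ manifolds $M_{A_j}\times(S^1)^{n-3}$ have pairwise non-isomorphic fundamental groups. Every $n$-dimensional TQFT, over every field, takes the same value on all of them. In particular, there is no faithful $n$-dimensional TQFT, and no jointly faithful family of them.*

For example, no 3-dimensional TQFT distinguishes the torus bundles with monodromies
$$\begin{pmatrix}2&1\\625&313\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}2&25\\25&313\end{pmatrix}.$$
The theorem remains true for TQFTs with values in any $k$-linear symmetric monoidal category with finite-dimensional morphism spaces (§7).

Theorem A follows from a structure theorem that needs no monoidal structure. Let $\mathcal{C}ob$ be the category of non-empty closed connected surfaces and connected cobordisms, taken up to diffeomorphism relative to the boundary. Let $\mathbb T=\mathbb R^2/\mathbb Z^2$. A functor $V$ on $\mathcal{C}ob$ gives an action of $\Gamma$ on $V(\mathbb T)$ through mapping cylinders. Write $\Gamma(N)$ for the kernel of $\Gamma\to\mathrm{SL}_2(\mathbb Z/N)$, and put
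$$T=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad U=\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$
Extending scalars, we assume from now on that $k$ is algebraically closed.

**Definition.** A finite-dimensional representation $\rho:\Gamma\to\mathrm{GL}(E)$ is of *congruence type* if $\rho(g)=\alpha(g)\theta(g)$ for all $g\in\Gamma$, where:

* $\alpha:\mathrm{SL}_2(k)\to\mathrm{GL}(E)$ is an algebraic representation, trivial if $\operatorname{char}k>0$;
* $\theta:\Gamma\to\mathrm{GL}(E)$ is a representation that is trivial on some $\Gamma(N)$;
* the images of $\alpha$ and $\theta$ commute, and lie in the linear span of $\rho(\Gamma)$.

In characteristic zero, such a $\rho$ is a direct sum $\bigoplus_j\mathrm{Sym}^j(k^2)\otimes\theta_j$ in which each $\theta_j$ has a congruence kernel.

**Theorem B.** *Let $V$ be any functor from $\mathcal{C}ob$ to finite-dimensional $k$-vector spaces. Then the representation $\rho$ of $\Gamma$ on $V(\mathbb T)$ is of congruence type. The level of $\theta$ is the order of the semisimple part of $\rho(T)$ in characteristic zero, and the order of $\rho(T)$ otherwise.*

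**Theorem C.** *Let $\mathcal M$ be a modular tensor category over $k$, not necessarily semisimple. Every linear lift of Lyubashenko's projective representation of $\mathrm{SL}_2(\mathbb Z)$ attached to $\mathcal M$ and the closed torus is of congruence type.*

### The method

In [SZ, NS] the congruence property comes from a Galois symmetry of traces of rotation operators on spaces $\mathrm{Hom}(X,Y^{\otimes m})$. A general TQFT has no such spaces. We use instead the cobordisms $\mathbb T\to\mathbb T$ given by the exteriors of the closed braids $\delta^l$, where $\delta$ is the rotation of $m$ points. The Galois group acts on the profinite braid group itself, as in Furusho's work on profinite knots [Fur].

A Galois element sends $\delta$ to a conjugate of a power of $\delta$. On the other hand, it changes each standard braid generator only inside a four-holed sphere. The effect of such a change on $V$ is controlled by one representation, which does not depend on $m$. If $m$ is a large prime, then after a suitable reduction to a finite field the inertia group at $m$ has no effect on $V$. This gives a relation between the cobordisms for $\delta^l$ and $\delta$, and the relation forces Theorem B. The passage from a congruence property to torus bundles follows Funar.

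## 2. Locality

Until the end of the proof of Theorem B, fix $V$ and $\rho$ as in that theorem. We may assume $V(\mathbb T)\ne0$.

Let $F$ be a connected surface with non-empty boundary, and let $\mathrm{Mod}(F)$ be its mapping class group relative to the boundary. Suppose $F$ is embedded in the interior of a connected cobordism $W:\mathbb T\to\mathbb T$. For $\gamma\in\mathrm{Mod}(F)$, let $W_\gamma$ be the result of cutting $W$ along $F$ and regluing by $\gamma$.

**Lemma 2.1.** *There are a finite-dimensional representation $r_F$ of $\mathrm{Mod}(F)$ and a linear map $X_F$, depending only on $V$ and the abstract surface $F$, with the following property. For every $W$ and every embedding $F\subset\operatorname{int}W$ there is a linear map $Y$ such that*
$$V(W_\gamma)=Y\,r_F(\gamma)\,X_F\qquad\text{for all }\gamma\in\mathrm{Mod}(F).$$

*Proof.* Take the boundary connected sum of $\mathbb T\times[0,1]$, $F\times[0,1]$ and a handlebody of genus two. Perform the sums away from $\mathbb T\times\{0\}$ and $F\times\{1\}$. The result is a cobordism $C_F:\mathbb T\to\Sigma_F$, where $\Sigma_F$ is a connected surface containing $F=F\times\{1\}$. Let $X_F=V(C_F)$. Let $r_F$ be the action of $\mathrm{Mod}(F)$ on $V(\Sigma_F)$, where mapping classes are extended by the identity.

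Inside $W$, take a collar of the incoming boundary, a one-sided collar of $F$ and a small handlebody, and join them by two tubes. This gives a copy of $C_F$. The closure $C'$ of its complement is connected, because $W$ and $\Sigma_F$ are connected. Then $W_\gamma=C'\circ\mathrm{Cyl}(\gamma)\circ C_F$, and we take $Y=V(C')$. ∎

**Lemma 2.2.** *There is an integer $N\ge3$ with the following properties.*

1. *$\rho(T)^N$ is unipotent, and equals $1$ if $\operatorname{char}k>0$.*
2. *Let $F\subset\operatorname{int}W$ be any annulus, with Dehn twist $t$. Then $V(W_{t^{jN}})$ is a polynomial function of $j\in\mathbb Z$, constant if $\operatorname{char}k>0$.*

*Proof.* We use a standard determinant argument (compare [Bu]). For an annulus $F$, the surface $\Sigma_F$ has genus four, and the core of $F$ is non-separating. Cutting along the core gives a surface of genus three, whose mapping class group $H$ is perfect [Ko]. The image of $H$ in $\mathrm{Mod}(\Sigma_F)$ contains $t$ and commutes with $t$. So $H$ acts on each generalized eigenspace of $r_F(t)$, and it does so with determinant $1$. Hence the eigenvalues of $r_F(t)$ are roots of unity.

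Choose $N\geq 3$ so that $r_F(t)^N$ is unipotent, and equal to $1$ in positive characteristic. Lemma 2.1 gives (2). Applied to an annulus in the middle level of $\mathbb T\times[0,1]$, it gives $(\rho(T)^N-1)^i=Y(r_F(t)^{\pm N}-1)^iX_F$ for all $i$. This proves (1). ∎

Fix this $N$. In characteristic zero, write the Jordan decompositions as
$$\rho(T)=T_s\exp(e_+),\qquad\rho(U)=U_s\exp(e_-),$$
with $e_\pm$ nilpotent. In positive characteristic put $T_s=\rho(T)$, $U_s=\rho(U)$ and $e_\pm=0$, and read every exponential below as $1$. Since $U$ is conjugate to $T^{-1}$, we have $T_s^N=U_s^N=1$ in both cases.

For $m\equiv1\pmod N$ put
$$\Theta_m=T_s\exp(e_+/m).$$
Then $\Theta_m^m=\rho(T)$, and $\Theta_m^N$ is unipotent.

## 3. Two arithmetic statements

### 3.1. Finite quotients of braid groups

Let $B_m$ be the braid group, with standard generators $s_1,\dots,s_{m-1}$ and pure subgroup $P_m$. Put
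$$\delta=s_1s_2\cdots s_{m-1},\qquad y_i=s_{i-1}\cdots s_2s_1^2s_2\cdots s_{i-1}.$$
Up to conjugacy, $\delta$ is the rotation of a regular $m$-gon through $2\pi/m$. Let $F_2$ be the free group on $x,y$. For $2\le i\le m-1$ define
$$\iota_i:F_2\to P_m,\qquad x\mapsto y_i,\quad y\mapsto s_i^2.$$
We use the same symbol for the induced map of profinite completions.

Let $G_{\mathbb Q}=\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$, with cyclotomic character $\chi:G_{\mathbb Q}\to\widehat{\mathbb Z}^\times$. The group $\widehat F_2$ is the geometric étale fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$. The group $\widehat B_m$ is that of the $\mathbb Q$-variety $\mathcal X_m$ of monic polynomials of degree $m$ with distinct roots. Both therefore carry outer actions of $G_{\mathbb Q}$. We use the following known results.

**(G1)** (Drinfeld [Dr], Ihara [Ih], Ihara–Matsumoto [IM]; reviewed in [Fur, §1].) For each $\sigma\in G_{\mathbb Q}$ there is an element $f_\sigma$ of the closed commutator subgroup of $\widehat F_2$ such that the outer action of $\sigma$ on $\widehat F_2$ is represented by
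$$x\mapsto x^{\chi(\sigma)},\qquad y\mapsto f_\sigma^{-1}y^{\chi(\sigma)}f_\sigma,$$
and its outer action on $\widehat B_m$ is represented by
$$s_1\mapsto s_1^{\chi(\sigma)},\qquad s_i\mapsto\iota_i(f_\sigma)^{-1}\,s_i^{\chi(\sigma)}\,\iota_i(f_\sigma)\quad(i\ge2). \tag{2}$$

**(G2)** (Grothendieck's specialization theorem [SGA1, Exposé XIII].) Let $m$ be a prime, and let $\Pi$ be the maximal prime-to-$m$ quotient of $\widehat F_2$. The outer action on $\Pi$ of an inertia subgroup $I_m\subset G_{\mathbb Q}$ at $m$ is trivial.

**(G3)** ([RZ, Theorem 9.1.12].) The centralizer of $x$ in $\Pi$ is the closed subgroup generated by $x$. The same holds for $y$.

**Proposition 3.1.** *Let $m$ be an odd prime, and let $\varphi:B_m\to Q$ be a surjection onto a finite group. Suppose that every $\varphi(\iota_i(F_2))$ has order prime to $m$. Let $l$ be prime to $m$ and congruent to $1$ modulo the prime-to-$m$ part of $|Q|$. Then $\varphi(\delta^l)$ is conjugate to $\varphi(\delta)$.*

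*Proof.* We have $\chi(I_m)=\mathbb Z_m^\times\subset\prod_p\mathbb Z_p^\times$. Choose $\sigma\in I_m$ such that $\chi(\sigma)$ has $m$-component $l$. Its other components are $1$, so $\chi(\sigma)\equiv l\pmod{|Q|}$.

We first show that $f_\sigma=1$ in $\Pi$. On $\Pi$, the automorphism in (G1) fixes $x$ and sends $y$ to $f_\sigma^{-1}yf_\sigma$. By (G2) it is inner. By (G3) it is conjugation by a profinite power of $x$. Using (G3) again, $f_\sigma=y^bx^a$ in $\Pi$ for some $a,b\in\prod_{p\ne m}\mathbb Z_p$. Abelianizing gives $a=b=0$.

Extend $\varphi$ to $\widehat B_m$. By hypothesis each $\varphi\circ\iota_i$ factors through $\Pi$, so $\varphi(\iota_i(f_\sigma))=1$. Every $\varphi(s_i^2)$ has order prime to $m$; for $i=1$ use $s_1^2=y_2$. As $m$ is odd, every $\varphi(s_i)$ has order prime to $m$, and so $\varphi(s_i)^{\chi(\sigma)}=\varphi(s_i)$. Thus the automorphism (2), which we also call $\sigma$, satisfies $\varphi\circ\sigma=\varphi$.

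The morphism $\mathbb A^1\setminus\{0\}\to\mathcal X_m$, $w\mapsto z^m-w$, is defined over $\mathbb Q$. It sends a generator of the geometric fundamental group of $\mathbb A^1\setminus\{0\}$ to a conjugate of $\delta$. The Galois group acts on that fundamental group through $\chi$. By functoriality, $\sigma(\delta)$ is conjugate in $\widehat B_m$ to $\delta^{\chi(\sigma)}$. Applying $\varphi$ finishes the proof. ∎

### 3.2. Choosing a residue field

Here "finitely generated" means finitely generated as a ring. The residue fields of such a ring at maximal ideals are finite.

**Lemma 3.2.** *Let $R_0$ be a finitely generated domain and let $d\ge1$. For all sufficiently large primes $m$ the following holds. Every finitely generated domain $R\supset R_0$ has a maximal ideal $\mathfrak p$ such that $m$ does not divide $|\mathrm{GL}_d(R_0/(\mathfrak p\cap R_0))|$.*

The bound on $m$ does not depend on $R$.

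*Proof.* By Noether normalization there are integers $s,D\geq1$ such that $R_0[1/s]$ is generated by $D$ elements as a module over a polynomial subring $C$. Here $C=\mathbb Z[1/s][x_1,\dots,x_t]$ in characteristic zero. In characteristic $p$, $s=1$ and $C=\mathbb F_p[x_1,\dots,x_t]$.

Given $R$, Chevalley's theorem provides $0\ne c\in C$ such that every maximal ideal $\mathfrak a$ of $C$ not containing $c$ lies under a maximal ideal of $R[1/s]$. Let $\mathfrak p$ be the contraction of the latter ideal to $R$, and put $q=|C/\mathfrak a|$. Then $\mathfrak p$ is maximal, and $R_0/(\mathfrak p\cap R_0)=\mathbb F_{q^j}$ for some $j\le D$. The order of $\mathrm{GL}_d(\mathbb F_{q^j})$ is a power of $q$ times $\prod_{i=1}^d(q^{ij}-1)$. So it suffices to choose $\mathfrak a$ such that $q$ is a unit of order greater than $dD$ modulo $m$.

In characteristic zero, assume $m>dD+1$. Choose $a\in\mathbb Z^t$ with $c(a)\ne0$. By Dirichlet's theorem there is a prime $p$ that is a primitive root modulo $m$ and divides neither $s$ nor the numerator of $c(a)$. Take $\mathfrak a=(p,x_1-a_1,\dots,x_t-a_t)$.

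In characteristic $p$, assume $m>p^{dD}$, so that $p$ has order greater than $dD$ modulo $m$. The union of the fields $\mathbb F_{p^i}$ with $\gcd(i,m-1)=1$ is an infinite field. So there is a point with coordinates in this field at which $c\ne0$. Let $\mathfrak a$ be the kernel of evaluation at that point. Then $q=p^i$ with $\gcd(i,m-1)=1$, so $q$ and $p$ have the same order modulo $m$. ∎

## 4. Galois symmetry of cable spaces

Let $\mathcal K_m\subset B_m$ be the set of braids whose permutation is an $m$-cycle. For $\beta\in\mathcal K_m$, the closure of $\beta$ is a knot in $D^2\times S^1$. Let $W(\beta)$ be its exterior.

Parametrize the outer boundary torus by the standard meridian and longitude. Parametrize the inner one by the meridian of the knot and by its push-off in a constant direction of $D^2$. Meridians run counterclockwise in $D^2$, and longitudes run positively around $S^1$. Then $W(\beta)$ is a cobordism $\mathbb T\to\mathbb T$ from the inner torus to the outer one. Put
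$$\tau(\beta)=V(W(\beta)).$$
An isotopy through closed braids preserves the constant-direction framing. Hence $\tau$ is invariant under conjugation by $B_m$.

For a primitive vector $v\in\mathbb Z^2$, let $t_v\in\Gamma$ be the Dehn twist $v'\mapsto v'+\det(v,v')v$. Thus $t_{(1,0)}=T$, $t_{(0,1)}=U^{-1}$ and $t_{gv}=gt_vg^{-1}$.

**Lemma 4.1.** *For $l$ prime to $m$,*
$$\tau(\delta^{l+m})\,\rho(T)^m=\rho(T)\,\tau(\delta^l), \tag{3}$$
$$\rho(t_{(l,m)})\,\tau(\delta^l)=\tau(\delta^l)\,\rho(t_{(l,1)}). \tag{4}$$
*Moreover, $\tau(\delta)$ is invertible for all sufficiently large $m\equiv1\pmod N$.*

*Proof.* The closure of $\delta^l$ is $K_l=\{(u^l/2,u^m):|u|=1\}$. As its tubular neighbourhood we take a union of small round discs in the slices $D^2\times\{w\}$.

The diffeomorphism $(z,w)\mapsto(zw,w)$ carries $K_l$ to $K_{l+m}$. It acts by $T$ on the outer torus and by $T^m$ on the inner torus. This gives (3).

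The points $(ru^l,u^m)$ of $W(\delta^l)$ with $r>1/2$ form an annulus. It joins the curve $(l,1)$ on the inner torus to the curve $(l,m)$ on the outer torus. Twisting along this annulus gives (4).

For the last claim, let $E_j$ be the result of integral $j$-surgery on an essential curve in $\mathbb T\times\{1/2\}\subset\mathbb T\times[0,1]$, measured relative to the surface framing. The circle action $u\cdot(z,w)=(uz,u^mw)$ on $W(\delta)$ is free away from the core $\{0\}\times S^1$. Removing a neighbourhood of the core leaves a trivial circle bundle over a pair of pants.

Let $\mu_0,\lambda_0$ be the meridian and longitude of the core. The orbits on the new boundary torus have class $h=\mu_0+m\lambda_0$. So we can choose a section of the bundle with boundary $\lambda_0$ on that torus. This identifies the bundle with the exterior of the surgery curve, with meridian $\pm\lambda_0$ and framing $h$. The filling slope is $\mu_0=h-m\lambda_0$. Therefore $W(\delta)$ equals $E_{\pm m}$, up to composition with mapping cylinders on both sides.

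The cobordisms $E_{\pm1}$ are mapping cylinders of Dehn twists, so $V(E_{\pm1})$ is invertible. We obtain $E_{\pm1+jN}$ from $E_{\pm1}$ by twisting $jN$ times along an annulus in the boundary of the surgery solid torus. By Lemma 2.2, $\det V(E_{\pm1+jN})$ is a polynomial in $j$, constant in positive characteristic. It is non-zero at $j=0$, and hence for all but finitely many $j$. ∎

For $m\equiv1\pmod N$ and $l$ prime to $m$, define
$$\Phi_m(l)=\Theta_m^{-l}\,\tau(\delta^l)\,\rho(T)^l.$$
By (3), $\Phi_m(l+m)=\Phi_m(l)$. The next proposition is the main step of the paper.

**Proposition 4.2.** *For every sufficiently large prime $m\equiv1\pmod N$, the operator $\Phi_m(l)$ does not depend on $l$.*

*Proof.* Let $D_m$ be the disc with $m$ holes. Regard $P_m$ as a subgroup of $\mathrm{Mod}(D_m)$ by moving the holes by translations. For $\gamma\in P_m$, the cobordism $W(\beta\gamma)$ is obtained from $W(\beta)$ by cutting along a fibre $D_m$ and regluing by $\gamma$. Since $\gamma$ is the identity near the boundary, we may shrink this fibre slightly into the interior.

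The map $\iota_i$ is the cabling map that replaces the first strand of a braid in $F_2=\langle s_1^2,s_2^2\rangle\subset P_3$ by $i-1$ parallel strands. It is induced by a subsurface $D_3\subset D_m$. One hole of this subsurface surrounds the first $i-1$ holes of $D_m$, and its other holes are holes $i$ and $i+1$. So for $w\in F_2$, the cobordism $W(\beta\iota_i(w))$ is obtained from $W(\beta)$ by regluing along a copy of $D_3$ by $w$.

*Step 1: data independent of $m$.* Choose $w_1=1,w_2,\dots,w_d\in F_2$ whose images under $r_{D_3}$ form a basis of the algebra spanned by $r_{D_3}(F_2)$. Let $L:F_2\to\mathrm{GL}_d(k)$ be the action on this algebra by left multiplication. Then $r_{D_3}(w)=\sum_aL(w)_{a1}\,r_{D_3}(w_a)$. Lemma 2.1 gives
$$\tau(\beta\,\iota_i(w))=\sum_{a=1}^dL(w)_{a1}\;\tau(\beta\,\iota_i(w_a)) \tag{5}$$
for all $m$, all $i$, all $\beta\in\mathcal K_m$ and all $w\in F_2$.

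Let $R_0\subset k$ be the ring generated by the entries of $L(x)^{\pm1}$ and $L(y)^{\pm1}$. Neither $d$ nor $R_0$ depends on $m$. Let $m\equiv1\pmod N$ be a prime, different from $\operatorname{char}k$ and large enough for Lemma 3.2.

*Step 2: reduction to a finite field.* Fix bases of the vector spaces involved. Suppose that $\Phi_m(l)-\Phi_m(1)$ has a non-zero entry $z$ for some $l$.

The set $\mathcal K_m$ is a finite union of cosets $\beta_bP_m$. By Lemma 2.1,
$$\tau(\beta_b\gamma)=Y_b\,r_{D_m}(\gamma)\,X_{D_m}\qquad(\gamma\in P_m). \tag{6}$$
The group $P_m$ is finitely generated. So there is a finitely generated ring $R\subset k$ containing $R_0$, $1/m$, $1/z$ and all entries of the matrices $\Theta_m^{\pm1}$, $Y_b$, $X_{D_m}$ and $r_{D_m}(\gamma)$ for $\gamma\in P_m$. In particular, every $\tau(\beta)$ has entries in $R$. Choose $\mathfrak p\subset R$ as in Lemma 3.2, and write a bar for reduction modulo $\mathfrak p$.

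*Step 3: a finite quotient of $B_m$.* Let
$$H=\{\gamma\in P_m:\ \bar\tau(\beta\gamma)=\bar\tau(\beta)\text{ for all }\beta\in\mathcal K_m\}.$$
This is a subgroup. It is normal in $B_m$, because $\bar\tau$ is conjugation invariant. By (6) it contains the kernel of $\bar r_{D_m}$ on $P_m$. So $Q=B_m/H$ is finite.

By (5), $H$ contains $\iota_i(\ker\bar L)$. Hence the image of $\iota_i(F_2)$ in $Q$ is a quotient of $\bar L(F_2)\subset\mathrm{GL}_d(R_0/(\mathfrak p\cap R_0))$. Its order is prime to $m$. So Proposition 3.1 applies to $Q$.

*Step 4: conclusion.* The order of $\bar\Theta_m$ is prime to $m$, because $\bar\Theta_m^N$ is unipotent and $R/\mathfrak p$ has characteristic different from $m$. Choose $l'\equiv l\pmod m$ such that $l'\equiv1$ both modulo this order and modulo the prime-to-$m$ part of $|Q|$.

By Proposition 3.1, $\delta^{l'}\in g\delta g^{-1}H$ for some $g\in B_m$. Thus $\bar\tau(\delta^{l'})=\bar\tau(\delta)$. Also $\bar\Theta_m^{l'}=\bar\Theta_m$, and taking $m$-th powers gives $\bar\rho(T)^{l'}=\bar\rho(T)$. Hence
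$$\bar\Phi_m(l)=\bar\Phi_m(l')=\bar\Phi_m(1).$$
So $\bar z=0$. This is impossible, since $z$ is a unit of $R$. ∎

## 5. A criterion for congruence type

This section is independent of $V$.

**Lemma 5.1.** *For every $N\geq 1$, the group $[\Gamma,\Gamma(N)]$ contains $\Gamma(24N)$.*

*Proof.* Put $M=12N$. By Beyl's theorem [Be], $H_2(\mathrm{SL}_2(\mathbb Z/M);\mathbb Z)$ has order at most two. In the exact sequence
$$H_2(\Gamma/\Gamma(M))\to\Gamma(M)/[\Gamma,\Gamma(M)]\to H_1(\Gamma)$$
the last map is zero, since $\Gamma(12)\subset[\Gamma,\Gamma]$. So $[\Gamma,\Gamma(M)]$ has index at most two in $\Gamma(M)$.

The map
$$1+M\begin{pmatrix}a&b\\c&d\end{pmatrix}\longmapsto a+b+c\pmod2$$
is a surjective homomorphism $\Gamma(M)\to\mathbb Z/2$. Using $a\equiv d\pmod 2$, one checks that it is invariant under conjugation by $T$ and $U$. So its kernel equals $[\Gamma,\Gamma(M)]$. This kernel contains $\Gamma(2M)$. ∎

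**Proposition 5.2.** *Let $\rho:\Gamma\to\mathrm{GL}(E)$ be a finite-dimensional representation. Suppose that for some $N$ the function*
$$\Gamma(N)\to\mathrm{End}(E),\qquad\gamma\mapsto\rho(\gamma U\gamma^{-1})$$
*satisfies the following condition.*

* *If $\operatorname{char}k>0$, it is constant.*
* *If $\operatorname{char}k=0$, it is the restriction of a rational map $\Psi$ on $\mathrm{SL}_2$ that is regular at every point of $\Gamma(N)$.*

*Then $\rho$ is of congruence type, and the level of $\theta$ is as stated in Theorem B.*

*Proof.* The conjugates of $U$ generate $\Gamma$. In positive characteristic, the normal subgroup $\rho(\Gamma(N))$ commutes with $\rho(U)$, so it is central in $\rho(\Gamma)$. By Lemma 5.1 we may take $\alpha=1$ and $\theta=\rho$.

Now let $\operatorname{char}k=0$. Let $G\subset\mathrm{SL}_2\times\mathrm{GL}(E)$ be the Zariski closure of $\{(\gamma,\rho(\gamma)):\gamma\in\Gamma(N)\}$. It maps onto $\mathrm{SL}_2$, and it is normalized by $(g,\rho(g))$ for every $g\in\Gamma$. Let $K=\{h:(1,h)\in G\}$.

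By density, $h\rho(U)h^{-1}=\Psi(x)$ for all $(x,h)\in G$ such that $\Psi$ is regular at $x$. Taking $x=1$ shows that $K$ commutes with $\rho(U)$. As $\rho(\Gamma)$ normalizes $K$, it follows that $K$ commutes with all of $\rho(\Gamma)$.

Thus $G$ is a central extension of $\mathrm{SL}_2$ by $K$. By the Levi decomposition and the simple connectivity of $\mathrm{SL}_2$, it has an algebraic homomorphic section $x\mapsto(x,\alpha(x))$. The image of this section is $[G,G]$, so it is normalized by every $(g,\rho(g))$. This means that
$$\rho(g)\alpha(x)\rho(g)^{-1}=\alpha(gxg^{-1}).$$
Consequently $\theta(g):=\alpha(g)^{-1}\rho(g)$ commutes with the image of $\alpha$, and $\theta$ is a homomorphism.

The image of $\alpha$ lies in the Zariski closure of $\rho(\Gamma)$. So the images of $\alpha$ and $\theta$ lie in the span of $\rho(\Gamma)$. Since $\theta(\Gamma(N))\subset K$, this subgroup is central in $\theta(\Gamma)$. By Lemma 5.1, $\theta$ is trivial on $\Gamma(24N)$. As $\alpha(T)$ is unipotent, $\theta(T)$ is the semisimple part of $\rho(T)$.

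It remains to show, in any characteristic, that $\theta$ is trivial on $\Gamma(n)$, where $n$ is the order of $\theta(T)$. This is Wohlfahrt's level theorem, and we recall the argument. By the Chinese remainder theorem, it suffices to show that the normal closure of $T^n$ in $\mathrm{SL}_2(\mathbb Z/p^a)$ contains every matrix congruent to $1$ modulo $n$. If $p\nmid n$, the normal closure is the whole group. If $p\mid n$, it contains $T^x$, $U^x$ and $U^{-1}T^xU$ for all multiples $x$ of $n$. The last matrix has upper left entry $1+x$. Two matrices congruent to $1$ modulo $n$ with the same upper left entry differ by a power of $U^n$ on the left and a power of $T^n$ on the right. This proves the claim. ∎

## 6. The congruence theorems

### Proof of Theorem B

Let $m\equiv1\pmod N$ be a prime large enough for Lemma 4.1 and Proposition 4.2. Let $l$ be prime to $m$. Since $t_{(l,1)}=T^lt_{(0,1)}T^{-l}$, equation (4) gives
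$$\Theta_m^{-l}\rho(t_{(l,m)})\Theta_m^l\;\Phi_m(l)=\Phi_m(l)\,\rho(t_{(0,1)}).$$
The operator $\Phi_m(l)=\Phi_m(1)$ is invertible. So $\Theta_m^{-l}\rho(t_{(l,m)})\Theta_m^l$ does not depend on $l$, and
$$\rho(t_{(l,m)})=\Theta_m^{l-1}\,\rho(t_{(1,m)})\,\Theta_m^{1-l}. \tag{7}$$

Define
$$P(b,d)=T_s^{-1}\exp\!\Big(\frac{b-1}{d}\,e_+\Big)\exp\big((d-1)e_-\big).$$
The entries of $P(b,d)^{\pm1}$ are polynomials in $b$, $d$ and $1/d$. In positive characteristic they are constant. We claim that
$$\rho(t_{(b,d)})=P(b,d)\,\rho(t_{(1,1)})\,P(b,d)^{-1} \tag{8}$$
for every primitive vector $(b,d)\equiv(0,1)\pmod N$.

If $d$ is a sufficiently large prime, (8) follows from (7) and the identity $t_{(1,d)}=U^{d-1}t_{(1,1)}U^{1-d}$.

If $b=0$, then $d=1$ because $N\ge3$. In this case $P(0,1)=\rho(T)^{-1}$, and (8) holds.

If $b\ne0$, consider (8) for the vectors $(b,d+jNb)=U^{jN}(b,d)$, with $j\in\mathbb Z$. The left side is
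$$\exp(jNe_-)\,\rho(t_{(b,d)})\,\exp(-jNe_-),$$
which is polynomial in $j$. The right side is a rational function of $j$, regular at every integer. In positive characteristic both sides are constant. Since $\gcd(d,Nb)=1$, Dirichlet's theorem shows that $d+jNb$ is a large prime for infinitely many $j$. The two sides agree for these $j$, and therefore also for $j=0$. This proves (8).

If $\gamma\in\Gamma(N)$ has second column $(b,d)$, then $d\ne0$ and $\gamma U\gamma^{-1}=t_{(b,d)}^{-1}$. So (8) verifies the hypothesis of Proposition 5.2. ∎

### Proof of Theorem C

Here a modular tensor category is a finite ribbon category whose transparent objects are direct sums of the unit. We use the TQFT $V_{\mathcal M}$ of De Renzi, Gainutdinov, Geer, Patureau-Mirand and Runkel [DG1], which has the following properties.

* It assigns finite-dimensional spaces to closed surfaces equipped with a Lagrangian in $H_1(-;\mathbb R)$.
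* It assigns linear maps to admissible pairs $(W,n)$, where $W$ is a cobordism and $n\in\mathbb Z$. Every connected cobordism with non-empty incoming boundary is admissible.
* Changing $n$ by one multiplies the map by a fixed non-zero scalar. Under composition the integers add, with a correction given by a Maslov index.

By [DG2], the projective action of $\Gamma$ on the dual of $V_{\mathcal M}(\mathbb T)$ is equivalent to Lyubashenko's [Ly]. Congruence type is preserved by duality. So it suffices to treat a linear lift $\rho$ of the action on $V_{\mathcal M}(\mathbb T)$.

Choose a Lagrangian $\lambda_\Sigma$ for each object $\Sigma$ of $\mathcal{C}ob$, and put
$$V(\Sigma)=V_{\mathcal M}(\Sigma,\lambda_\Sigma)\otimes V_{\mathcal M}(-\Sigma,\lambda_\Sigma),\qquad V(W)=V_{\mathcal M}(W,0)\otimes V_{\mathcal M}(-W,0).$$
Reversing orientation changes the sign of the Maslov index, so the two corrections cancel. Hence $V$ is a functor on $\mathcal{C}ob$.

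By Theorem B, the restriction of its torus representation $\rho_V$ to some $\Gamma(N)$ is algebraic, and trivial in positive characteristic. Each $\rho_V(\gamma)$ is the tensor product of $\rho(\gamma)$ with an invertible operator. Therefore
$$\rho(\gamma U\gamma^{-1})\otimes1=\rho_V(\gamma)\,(\rho(U)\otimes1)\,\rho_V(\gamma)^{-1}.$$
So $\rho$ satisfies the hypothesis of Proposition 5.2. ∎

## 7. Indistinguishable manifolds

Let $I$ be a $k$-valued invariant of closed connected oriented 3-manifolds. Say that $I$ has *finite rank* if, for every non-empty closed surface $\Sigma$, connected or not, the matrix $\big(I(X\cup_\Sigma Y)\big)_{X,Y}$ has finite rank. Here $X$ and $Y$ range over connected manifolds with boundaries $\Sigma$ and $-\Sigma$.

The invariant of a TQFT has finite rank. More generally, let $Z$ be a TQFT with values in a $k$-linear symmetric monoidal category with finite-dimensional morphism spaces. Composing $Z$ with any linear functional on $\mathrm{End}(\mathbf 1)$ gives an invariant of finite rank, because the morphisms $Z(X)$ lie in the finite-dimensional space $\mathrm{Hom}(\mathbf 1,Z(\Sigma))$.

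**Theorem 7.1.** *Let $A,B\in\Gamma$ satisfy $|\operatorname{tr}A|>2$, and suppose that they are conjugate in $\mathrm{SL}_2(\mathbb Z/N)$ for every $N$. Then $I(M_A)=I(M_B)$ for every invariant $I$ of finite rank.*

*Proof.* For $W:\mathbb T\to\mathbb T$ in $\mathcal{C}ob$, let $\operatorname{tr}_I(W)$ be the value of $I$ on the manifold obtained by gluing the two ends of $W$. Extend $\operatorname{tr}_I$ linearly, and define
$$V(\Sigma)=k[\mathcal{C}ob(\mathbb T,\Sigma)]\,\big/\,\{u:\operatorname{tr}_I(Y\circ u)=0\text{ for all }Y\in\mathcal{C}ob(\Sigma,\mathbb T)\}.$$
Composition makes $V$ a functor. The finite rank condition for $\Sigma\sqcup-\mathbb T$ shows that $V(\Sigma)$ is finite-dimensional.

Since $\operatorname{tr}_I(WW')=\operatorname{tr}_I(W'W)$, the space $V(\mathbb T)$ is an algebra, and $\operatorname{tr}_I$ is a trace on it. The operator $\rho(g)$ is left multiplication by the class $[g]$ of the mapping cylinder.

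By Theorem B, $\rho=\alpha\theta$ with $\theta$ trivial on some $\Gamma(N)$. Choose $g\in\Gamma$ with $gAg^{-1}\equiv B\pmod N$. The traces of $A$ and $B$ agree modulo every integer, so they are equal, and they differ from $\pm2$. In characteristic zero we can therefore choose $x\in\mathrm{SL}_2(k)$ with $xAx^{-1}=B$. In positive characteristic put $x=1$.

Then $\alpha(x)\theta(g)$ conjugates $\rho(A)$ to $\rho(B)$. This operator and its inverse lie in the span of $\rho(\Gamma)$. So $[A]$ and $[B]$ are conjugate in the algebra $V(\mathbb T)$, and
$$I(M_A)=\operatorname{tr}_I[A]=\operatorname{tr}_I[B]=I(M_B).\qquad∎$$

Matrices that are conjugate modulo every integer, but not over $\mathbb Z$, were found by Stebe [St] and used by Funar [Fun]. We verify the family (1) directly.

**Lemma 7.2.** *The matrices $A_0,\dots,A_r$ are conjugate in $\mathrm{SL}_2(\mathbb Z/N)$ for every $N$. For $i\ne j$, the matrix $A_i$ is not conjugate in $\mathrm{GL}_2(\mathbb Z)$ to $A_j^{\pm1}$.*

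*Proof.* The matrix $\mathrm{diag}(5^j,5^{-j})$ conjugates $A_0$ to $A_j$. It lies in $\mathrm{SL}_2(\mathbb Z_p)$ for every $p\ne5$.

The common characteristic polynomial of the $A_j$ has the distinct roots $2$ and $3$ modulo $5$. By Hensel's lemma, each $A_j$ has an eigenbasis of $\mathbb Z_5^2$, with the same ordered pair of eigenvalues for all $j$. We can rescale this basis to have determinant one. So the $A_j$ are also conjugate in $\mathrm{SL}_2(\mathbb Z_5)$. The Chinese remainder theorem gives the first claim.

For the second claim we use the classical description of the conjugacy classes of trace greater than $2$ in $\Gamma$. Each contains a positive word in $T$ and $U$ involving both letters, and this word is unique up to cyclic permutation. Conjugation by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ exchanges the two letters. The inverse of a matrix in $\Gamma$ is conjugate to its transpose, and transposition reverses the word and exchanges the letters. So the multiset of block lengths of the cyclic word is invariant under inversion and under conjugation in $\mathrm{GL}_2(\mathbb Z)$.

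Direct multiplication gives
$$A_j=U^{a_j}\,T\,U\,T^{b_j},\qquad a_j=\frac{25^{2r-j}-1}2,\quad b_j=\frac{25^j-1}2.$$
The multiset of block lengths is $\{a_0+1,1\}$ for $j=0$, and $\{a_j,b_j,1,1\}$ for $1\le j\le r$. These multisets are pairwise distinct. ∎

### Proof of Theorem A

If $Z$ is an $n$-dimensional TQFT, then $Z(-\times(S^1)^{n-3})$ is a 3-dimensional TQFT. By Theorem 7.1 and Lemma 7.2, it takes the same value on all the $M_{A_j}$. The same argument applies to the more general targets described at the start of this section.

The group $\pi_1(M_{A_j})=\mathbb Z^2\rtimes_{A_j}\mathbb Z$ has trivial centre. So it is the quotient of $\pi_1(M_{A_j}\times(S^1)^{n-3})$ by its centre. Its subgroup $\mathbb Z^2$ is the kernel of the map to first homology modulo torsion, because $\det(A_j-1)\ne0$. An isomorphism between the fundamental groups for $i$ and $j$ would therefore conjugate $A_i$ to $A_j^{\pm1}$ in $\mathrm{GL}_2(\mathbb Z)$. By Lemma 7.2 this forces $i=j$.

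Thus these manifolds are distinct morphisms $\emptyset\to\emptyset$ with the same image under every TQFT. ∎

Any single TQFT already fails on lens spaces.

**Corollary 7.3.** *For every 3-dimensional TQFT $Z$ there is an integer $N$ such that $Z(L(p,q))=Z(L(p,q'))$ whenever $p\ge1$, the integers $q,q'$ are prime to $p$, and $q\equiv q'\pmod N$.*

*Proof.* Write $\rho=\alpha\theta$ with $\theta$ trivial on $\Gamma(N)$. We have $Z(L(p,q))=u\rho(g)v$, where $g\in\Gamma$ has first column $(q,p)$. Here $v$ and $u$ are the vector and covector of the solid torus with meridian $(1,0)$.

Both $u$ and $v$ are fixed by $\rho(T)$. Hence they are fixed by $\theta(T)$ and by $\alpha(x)$ for every upper unitriangular $x$; in characteristic zero this follows from the Jordan decomposition. So $\theta(g)v$ depends only on $(q,p)$ modulo $N$. This settles the case of positive characteristic.

In characteristic zero, $g=x\left(\begin{smallmatrix}0&-1/p\\p&0\end{smallmatrix}\right)x'$ with $x,x'$ upper unitriangular. Since $\alpha$ and $\theta$ commute,
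$$Z(L(p,q))=u\;\alpha\!\begin{pmatrix}0&-1/p\\p&0\end{pmatrix}\theta(g)\,v.$$
This depends only on $p$ and on $q$ modulo $N$. ∎

The 3-manifolds in Theorem A have Sol geometry. We do not decide whether TQFTs, taken together, distinguish closed hyperbolic 3-manifolds.
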